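\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Var}{\operatorname{Var}}

\title{Edwards--Wilkinson limit for the Ising interface\\ under Glauber dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat-bath dynamics of the two-dimensional Ising model at a fixed, sufficiently low positive temperature, in a box of size $N$ with Dobrushin boundary condition. Horizontal distances are divided by $N$, heights by $\sqrt N$ and time by $N^2$. We prove that the interface converges to the solution of the stochastic heat equation with additive space-time white noise, and that the mobility in this equation is strictly positive. The result holds in equilibrium and for non-equilibrium initial interfaces, including the flat ground state. The proof rests on showing that, on the diffusive time scale, the dynamics forgets everything except the normal displacement of the interface.
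\end{abstract}

\section{Introduction}

The idea that a phase boundary moves so as to lower its surface energy, at a rate set by a mobility, goes back to Lifshitz \cite{Li}. Spohn \cite{Sp} developed it for stochastic lattice models, expressed the mobility by Green--Kubo formulas, and discussed the thermal fluctuations of the boundary. For a flat interface in the plane, this theory predicts that the height obeys the Edwards--Wilkinson equation
\begin{equation}\label{EW}
\partial_t\psi=\mu\kappa\,\partial_z^2\psi+\sqrt{2\mu}\,\dot W(t,z),
\end{equation}
where $\kappa$ is the stiffness, $\mu$ is the mobility and $\dot W$ is a space-time white noise.

For the nearest-neighbour Ising model, the static part of this prediction is a theorem: the interface converges to a Brownian bridge \cite{Hi}, \cite{DH}, \cite{GI}. Interface motion has been derived in models without a fluctuating bulk, such as the zero temperature dynamics \cite{Sp}, \cite{LST} and a related contour dynamics \cite{Da}. Equations of the type \eqref{EW} are known for $\nabla\phi$ models \cite{GOS}. At a fixed positive temperature, work on the Ising dynamics has concentrated on the mixing time, for which subexponential \cite{MT}, quasi-polynomial \cite{LMST} and, very recently, polynomial \cite{GG} bounds have been obtained. Such bounds do not identify the motion of the interface. To our knowledge, \eqref{EW} has not been derived from this dynamics at any fixed positive temperature. We derive it for all sufficiently low temperatures; see Theorem \ref{main}.

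The heuristic picture is the one used by Funaki \cite{Fu} for mesoscopic SPDEs, and by Funaki, Landim and Sethuraman \cite{FLS} for Glauber--Kawasaki dynamics with slowly diverging reaction rate. There the semigroup linearized around a flat transition layer converges to the projection onto its translation mode. The density fluctuation therefore reduces to a displacement of the layer, and this displacement solves a stochastic heat equation. At fixed temperature the Ising model has no small parameter in which to linearize. We prove instead, by monotone coupling, an analogue of the projection. In this analogy, relaxation inside the pure phases replaces the spectral gap, and exact invariance under vertical shifts replaces the zero eigenvalue.

Section \ref{s:set} introduces the dynamics and a family of auxiliary stationary processes. Section \ref{s:proj} establishes the projection. Section \ref{s:gauss} states the theorem and deduces it from two propositions.

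The first of these is proved in Section \ref{s:mob}. A barrier argument shows that distant parts of the interface move almost independently over short times, and this yields the existence of $\mu$. The second is proved in Section \ref{s:pos}. Exchanging neighbouring pieces of the interface bounds the Dirichlet form from below, and this yields $\mu>0$. Appendix \ref{a:ren} treats the static structure of the interface. Appendix \ref{a:LMST} applies \cite{LMST}, which is the only mixing result we use.

Apart from one paragraph marked as formal, all arguments are rigorous. We do not treat temperatures close to the critical one, or tilted interfaces.

\section{Glauber dynamics and the interface}\label{s:set}

\subsection{Setting}

Sites are the points $x=(k,y)$ of $\Z\times(\Z+\frac12)$. \emph{Column} $k$ is the vertical line with abscissa $k$. Let
\[
\Lambda_N=\{(k,y):1\le k\le N-1,\ |y|<N\},
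\]
and fix the spins outside $\Lambda_N$ to be $-\operatorname{sgn}y$. The Gibbs weight is $\exp(\beta\sum_{x\sim x'}\si(x)\si(x'))$. Throughout, $\beta\ge\beta_0$ for a large absolute constant $\beta_0$. Constants $C$ may depend on $\beta$.

Every site carries a rate one Poisson clock with independent uniform marks. When the clock rings, the spin is redrawn from its conditional Gibbs law, monotonically in the mark. Thus two processes that use the same clocks in a set $R$ stay ordered in $R$ as long as they are ordered on its outer boundary $\partial R$.

A \emph{contour} is a connected component of the set of dual edges that separate unequal spins, at least one of which lies in the domain. One contour $\ga$, the \emph{interface}, joins the two points where the boundary condition changes sign. The others are closed. Let $\si^\ga$ be the configuration whose only contour is $\ga$, and define
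\begin{equation}\label{height}
h(k)=\frac12\sum_y\big(\si^\ga(k,y)+\operatorname{sgn}y\big),\qquad
h^N(t,z)=N^{-1/2}h_{N^2t}(Nz),\quad z\in[0,1].
\end{equation}
Here $h$ is interpolated linearly between columns. The integer $h(k)$ lies between the lowest and the highest crossing of column $k$ by $\ga$.

Let $\psi_0\in C[0,1]$ vanish at $0$ and $1$. Initial data are called \emph{prepared with profile $\psi_0$} if their interfaces $\ga_0$ are deterministic and satisfy
\begin{equation}\label{prep}
\lim_{N\to\infty}\ \max_{v=(v_1,v_2)\in\ga_0}\big|N^{-1/2}v_2-\psi_0(v_1/N)\big|=0,
\end{equation}
and if $\si_0$ either equals $\si^{\ga_0}$ or is drawn from the Gibbs measure conditioned on $\ga_0$.

For a set $V$ of dual vertices, the \emph{gas avoiding $V$} is the random family of disjoint closed contours that avoid $V$, with weight $\prod_\Gamma e^{-2\beta|\Gamma|}$. Under the Gibbs measure, the closed contours given $\ga$ form the gas avoiding the vertex set $V(\ga)$. By the Peierls argument, a gas contains prescribed contours with probability at most $\prod e^{-2\beta|\Gamma|}$. We use the following form of disagreement percolation \cite{vdB}.

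\begin{lem}\label{l:couple}
The gases avoiding $V$ and $V'$ can be coupled so that they differ only in a random edge set $K$. Each component of $K$ is a union of closed contours and meets $V\triangle V'$. A given finite set $K_0$ is a union of components of $K$ with probability at most $(3e^{-2\beta})^{|K_0|}$.
\end{lem}

\begin{proof}
Take independent samples $\Xi,\Xi'$, and let $K$ consist of the components of $\Xi\cup\Xi'$ that meet $V\triangle V'$. Exchanging $\Xi$ and $\Xi'$ outside $K$ is a weight-preserving involution. Hence the family equal to $\Xi'$ in $K$ and to $\Xi$ elsewhere has the law of $\Xi'$. There are at most $3^{|K_0|}$ ways to assign the edges of $K_0$ to $\Xi$, $\Xi'$ or both, and the Peierls bound applies to each. Infinite domains follow by a limit.
\end{proof}

\subsection{Equilibrium systems}

Consider the infinite strip of columns $1,\dots,N-1$. The boundary condition changes from $+$ to $-$ at height $0$ on column $0$, and at a random height $b$ on column $N$. Define $\pi_N$ by giving an interface $\ga$, with arbitrary $b$, the weight
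\begin{equation}\label{weight}
e^{-2\beta|\ga|}\,P\big(\text{the unconstrained gas in the strip avoids }V(\ga)\big),
\end{equation}
and then adding the gas avoiding $V(\ga)$. Given $b$, this is the Gibbs measure of the strip. The definitions \eqref{height} still apply, with $h(0)=0$ and $h(N)=b$.

We start from $\pi_N$ and update only the \emph{active} sites, those with $|y|<3N$. This is a mixture of finite reversible chains. Its semigroup is denoted by $P_t$, and its Dirichlet form is
\[
\cE_N(F)=\sum_{x\text{ active}}E[\Var_xF],
\]
where $\Var_x$ is the variance given all spins except $\si(x)$. An \emph{equilibrium system of size $N$} is a translate of this process. The vertical translation may depend on initial data, but not on the clocks. Seen from its own position, every such system has the same law.

The next proposition is proved in Appendix \ref{a:ren}. It holds outside an event that is exponentially unlikely in $N$, also after weighting by powers of $|\ga|$. We ignore that event.

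\begin{prop}\label{p:ren}
One can attach to $\ga$ random decorations, conditionally independent of the closed contours, with the following properties. The decorated interface $\om$ is divided into pieces $\om_0,\om_1,\dots,\om_n,\om_*$ by columns that $\ga$ crosses exactly once. A piece has a span $a\ge1$, a height increment $\xi$ and an excess $|\om|=|\om|_1+|\om|_2$, where $|\om|_1\ge2(a-1)$. It contains at most $a+|\om|$ edges of $\ga$, of which at most $|\om|_2$ are vertical. The law of $\om$ is proportional to
\[
q(\om_0)\,p(\om_1)\cdots p(\om_n)\,q_*(\om_*)\,1_{\{a_0+\dots+a_n+a_*=N\}}.
\]
The probability measures $p,q,q_*$ do not depend on $N$, and they integrate $e^{(2\beta-c_0)|\om|}$ for an absolute constant $c_0$. The measure $p$ is invariant under vertical reflection and charges $\{a=1\}$ and $\{\xi\ne0\}$.
\end{prop}

We call $\om_1,\dots,\om_n$ the \emph{inner} pieces, and write $k_i$ for the initial column of $\om_i$. Put
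\[
\bar a=E_p[a],\qquad \bar s=E_p[\xi^2],\qquad \kappa=\bar a/\bar s.
\]
Let $\cX=\{g\in C[0,1]:g(0)=0\}$, and let $\W$ be the law on $\cX$ of Brownian motion with variance $z/\kappa$.

We shall compare systems whose sizes lie in $[L,L^{1.1}]$; when $L$ is not specified, $L=N$. Set
\[
\ell=\lceil\log^2L\rceil,\qquad t_0=L^{1/100},\qquad r=\lceil L^{1/20}\rceil.
\]
A quantity is \emph{negligible} if it is $O(L^{-p})$ for every $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. A configuration is \emph{regular} if all closed contours that meet the active rows have at most $\ell$ edges, and
\begin{equation}\label{reg}
|v_2-h(k)|\le\ell^2(1+|v_1-k|)^{1/2}\quad\text{for all }v\in V(\ga),\ k\in[0,N].
\end{equation}

\begin{cor}\label{c:stat}
{\rm(a)} The law of the pieces is the law of independent pieces, conditioned on an event whose probability is bounded below.

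{\rm(b)} The excess of a piece covering a given column has uniformly bounded moments. Moreover, $\|h(k)-h(j)\|_p\le C_p|k-j|^{1/2}$, and $h^N(0,\cdot)$ converges in law to $\W$.

{\rm(c)} W.o.p., all pieces at time $0$ have excess at most $\ell$, and $\si_t$ is regular for all $t\le L^3$.

{\rm(d)} Take at most $L$ intervals of columns, at distance at least $L^{1/2}$ from each other and from the sides. Up to a negligible error in total variation, the pieces over these intervals, modulo vertical shifts, are independent copies of those of the stationary renewal process defined by $p$.
\end{cor}

\begin{proof}
The event in (a) is that $a_0+\dots+a_n+a_*=N$ for some $n$, so (a) follows from the renewal theorem. Together with the exponential tails, it gives the bounds on excesses.

Given the pieces up to reflection, the signs of the inner increments are independent and fair. Khintchine's inequality gives the moment bound, and Hoeffding's inequality gives \eqref{reg} w.o.p. The functional central limit theorem gives the convergence, because $N^{-1}\sum_{k_i\le Nz}\xi_i^2\to z/\kappa$ in probability. Closed contours are controlled by the Peierls bound. Each update preserves $\pi_N$ and the expected number of updates is polynomial in $L$, so (c) follows. Statement (d) is the renewal theorem with exponential rate, valid for aperiodic spans with exponential tails.
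\end{proof}

\section{Projection onto the displacement of the interface}\label{s:proj}

\subsection{A priori bounds}

Write $H(\fa)=\sum_k\fa(k)h(k)$ and $|\fa|^2=\sum_k\fa(k)^2$. Let $\nabla_x$ denote the change caused by flipping the spin at $x$. Appendix \ref{a:ren} shows that under $\pi_N$
\begin{equation}\label{sens}
\Big\|\sum_x\big(\nabla_xH(\fa)\big)^2\Big\|_p\le C_p|\fa|^2.
\end{equation}

\begin{lem}\label{l:apriori}
For an equilibrium system, $p\ge2$ and $T\ge1$,
\begin{align}
\Big\|\sup_{t\le T}|H_t(\fa)-H_0(\fa)|\Big\|_p&\le C_p\sqrt T\,|\fa|,\label{LZ}\\
\Big\|\sup_{t\le T}|h_t(k)-h_0(k)|\Big\|_p&\le C_pT^{1/4}\qquad(T\le N^2).\label{quarter}
\end{align}
The processes $h^N$ are tight for the locally uniform topology, with continuous limits.
\end{lem}

\begin{proof}
By the forward--backward decomposition \cite{LZ},
\[
H_t-H_0=\tfrac12M_t-\tfrac12(\hat M_T-\hat M_{T-t}),
\]
where $M$ and $\hat M$ are the Dynkin martingales of $H(\fa)$ for the process and for its time reversal. Burkholder's inequality bounds $E\sup|M|^p$ by $C_p(E\lan M\ran_T^{p/2}+E\sum|\Delta M|^p)$. By \eqref{sens}, this is at most $C_p(T^{p/2}+T)|\fa|^p$, which proves \eqref{LZ}.

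For $1\le t\le N^2$, average $h$ over about $\sqrt t$ columns near $k$. Then \eqref{LZ} and Corollary \ref{c:stat}(b) give $\|h_t(k)-h_0(k)\|_p\le C_pt^{1/4}$. Kolmogorov's chaining over integer times gives \eqref{quarter} and tightness. Oscillations within unit time intervals are controlled by \eqref{LZ} with $T=1$ and large $p$.
\end{proof}

\subsection{Relaxation away from the interface}

For a site $x$ of the domain (strip or box), let $Q_x$ be a square of side $\ell$ in the domain, as nearly centred at $x$ as possible. For $t\ge t_0$, put $t_-=(\lfloor t/t_0\rfloor-1)t_0$. Let $\zeta^\pm$ be the dynamics in $Q_x$ with $\pm$ boundary condition, started at time $t_-$ from all spins $\pm$.

We call $x$ \emph{$\pm$-saturated} at time $t$ if $\si_t(x)=\zeta^\pm_t(x)$. A $+$-saturated spin is at least as large as the spin at $x$ of \emph{any} process that updates $Q_x$ with the same clocks. The reverse inequality holds for a $-$-saturated spin. The following lemma is proved in Appendix \ref{a:LMST}.

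\begin{lem}\label{l:sat}
{\rm(a)} In an equilibrium system, the following holds w.o.p.\ for all $t\in[t_0,L^3]$ and all $x=(k,y)$ with $|y-h(0)|\le2N$. The site $x$ is $+$-saturated if $y\le h_{t_-}(k)-r$, and $-$-saturated if $y\ge h_{t_-}(k)+r$.

{\rm(b)} Let $\e>0$, and consider prepared initial data in $\Lambda_N$. W.o.p., at time $t_0$, every site with $\pm\big(\sqrt N\psi_0(k/N)-y\big)\ge\e\sqrt N$ is $\pm$-saturated.
\end{lem}

Suppose that two systems use the same clocks and that $h'_{t_-}(k)\ge h_{t_-}(k)+2r$. Then each site of column $k$ in the above range is $-$-saturated for the first system or $+$-saturated for the second. Hence $\si_t\le\si'_t$ there, whatever the relation between their closed contours was at time $t_-$. We convert such an order into a bound on the interface as follows.

\begin{lem}\label{l:order}
Let $\si\le\si'$ on $R\cup\partial R$, where $R$ is a rectangle of active sites of $\si'$ and $\si'$ is regular. Let $v\in V(\ga)$ be at distance more than $r$ from those sides of $R$ that are not on a lateral boundary common to both systems. Then $v_2\le h'(v_1)+r$. The symmetric statement holds when $\si\ge\si'$.
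\end{lem}

\begin{proof}
Suppose $v_2>h'(v_1)+r$. By \eqref{reg}, the square of radius $r/2$ around $v$ lies above $\ga'$. In this square $\ga$ has a connected part of diameter at least $r/4$. Each of its edges borders a $+$ spin of $\si$, and hence of $\si'$. These sites are connected through shared corners, so a single closed contour of $\si'$ encloses them all. That contour has more than $\ell$ edges, a contradiction.
\end{proof}

\subsection{The projection}

The next proposition is our counterpart of the convergence to the translation mode in \cite[Proposition 3.3]{Fu}. We regard a function $F$ on $\cX$ also as the function $F(h^N)$ of the configuration, and set
\[
\mathcal R_N=\int_0^\infty e^{-t}P_{N^2t}\,dt.
\]

\begin{prop}\label{p:proj}
Let $F$ be bounded, increasing and Lipschitz on $\cX$, and put $u_N=\mathcal R_NF$. Every subsequence has a further subsequence along which $\|u_N-u(h^N)\|_2\to0$, for some bounded Lipschitz function $u$ on $\cX$.
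\end{prop}

\begin{proof}
Assume that the Lipschitz constant is $1$. Let $\mathcal G_N$ be the set of regular initial configurations from which Lemma \ref{l:sat}(a), or regularity up to time $N^3$, fails with probability at most $1/N$. Then $\pi_N(\mathcal G_N)\to1$.

Take $\si,\si'\in\mathcal G_N$. Shift $\si'$ upward by $j=\max|h-h'|+2r$, and run both processes with the same clocks. With probability at least $1-2/N$, saturation orders them on $\Lambda_N$ at time $t_0$. It also orders them on the top and bottom boundaries of $\Lambda_N$ during $[t_0,N^3]$. The lateral boundary conditions are ordered as well. By monotonicity and Lemma \ref{l:order}, we have $h_t\le h'_t+j+r$ during $[t_0,N^3]$, where $h'_t$ is measured with the shift undone. Since $F$ is increasing and Lipschitz,
\[
u_N(\si)\le u_N(\si')+\|h^N(\si)-h^N(\si')\|_\infty+o(1),
\]
uniformly on $\mathcal G_N$. Therefore the $1$-Lipschitz function
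\[
\tilde u_N(g)=\|F\|_\infty\wedge\inf_{\si\in\mathcal G_N}\big\{u_N(\si)+\|g-h^N(\si)\|_\infty\big\}
\]
satisfies $\tilde u_N(h^N)=u_N+o(1)$ on $\mathcal G_N$. The Arzel\`a--Ascoli theorem and the tightness of $h^N$ complete the proof.
\end{proof}

\section{Gaussian fluctuation of the interface}\label{s:gauss}

\subsection{The limit theorem}

\begin{thm}\label{main}
There is $\beta_0<\infty$ such that for every $\beta\ge\beta_0$ there are constants $\mu,\kappa\in(0,\infty)$ with the following property. Start the heat-bath dynamics in $\Lambda_N$ from data prepared with profile $\psi_0$, and let $0<s<T$. Then $h^N$ converges in law, uniformly on $[s,T]\times[0,1]$, to the solution of \eqref{EW} with
\[
\psi(0,\cdot)=\psi_0,\qquad\psi(t,0)=\psi(t,1)=0.
\]
The whole contour follows the height function:
\[
\sup_{s\le t\le T}\ \max_{v\in\ga_{N^2t}}\big|N^{-1/2}v_2-h^N(t,v_1/N)\big|\longrightarrow0\quad\text{in probability}.
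\]
\end{thm}

\begin{cor}\label{c:eq}
If the dynamics starts from the Gibbs measure in $\Lambda_N$, then $h^N$ converges in law, uniformly on $[0,T]\times[0,1]$, to the stationary solution of \eqref{EW} with zero boundary values.
\end{cor}

We first give a formal argument. By Proposition \ref{p:proj}, a limit of the equilibrium process is a Markov process of the height alone, reversible for $\W$. Its noise should be local. It should also be independent of the current height and slope, because vertical shifts are symmetries and the slope is small. Only one constant $\mu$ then remains, and reversibility forces the drift $\mu\kappa\partial_z^2\psi$.

Two propositions make this argument rigorous. Both concern the equilibrium system of size $N$. We write $\lan\cdot,\cdot\ran$ and $\|\cdot\|$ for the inner product and norm of $L^2[0,1]$.

\begin{prop}\label{p:short}
There is $\mu\in[0,\infty)$ such that, for every $\fa\in C[0,1]$,
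\[
\lim_{\de\downarrow0}\limsup_{N\to\infty}E\Big|\frac1{2\de}E\big[\lan h^N(\de)-h^N(0),\fa\ran^2\,\big|\,\si_0\big]-\mu\|\fa\|^2\Big|=0.
\]
\end{prop}

Let $e_j(z)=\sqrt2\sin\pi jz$ and $\hat g_j=\lan g-g(1)z,e_j\ran$. Under $\W$, the variables $g(1),\hat g_1,\hat g_2,\dots$ are independent centred Gaussians, and $\hat g_j$ has variance $(\kappa\pi^2j^2)^{-1}$. Let $\cC$ be the class of functions $G=f(g(1),\hat g_1,\dots,\hat g_m)$ with $f\in C_b^2$. For these, put
\[
DG=\sum_j\frac{\partial f}{\partial\hat g_j}\,e_j,\qquad\cE(G)=E_\W\|DG\|^2.
\]
We denote the closure of this form by $\cE$ again. Then $\mu\cE$ is the Dirichlet form of \eqref{EW} with the boundary values held fixed.

\begin{prop}\label{p:lower}
Let $u_N$ be uniformly bounded, with $\liminf N^2\cE_N(u_N)<\infty$. Suppose that $\|u_N-u(h^N)\|_2\to0$ for a bounded continuous $u$. Then $u$ belongs to the domain of $\cE$, and
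\[
\cE(u)\le C\liminf_{N\to\infty}N^2\cE_N(u_N).
\]
The same holds along subsequences.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Steps 1 and 2 follow the general pattern of convergence of Dirichlet forms on varying spaces \cite{KS}.

\emph{Step 1: the resolvent.} Take $F$, $u_N$, $u$ and a subsequence as in Proposition \ref{p:proj}. We have
\begin{equation}\label{energy}
N^2\cE_N(u_N)=E[(F-u_N)u_N]\le C,
\end{equation}
so $u$ lies in the domain of $\cE$. Define
\[
\cE_N^\de(f,f')=\de^{-1}E\big[f\,(1-P_{\de N^2})f'\big].
\]
By the spectral theorem, $\cE_N^\de(f)$ is non-increasing in $\de$ and at most $\|f\|_2^2/\de$.

Let $G\in\cC$. We have $\cE_N^\de(G)=(2\de)^{-1}E[(G(h^N(\de))-G(h^N(0)))^2]$. Expand $G$ by Taylor's formula, bound the remainder by \eqref{LZ}, and apply Proposition \ref{p:short} with polarization. This gives
\begin{equation}\label{form}
\lim_{\de\downarrow0}\limsup_N\big|\cE_N^\de(G',G)-\mu\cE(G',G)\big|=0,\qquad G,G'\in\cC.
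\end{equation}
By monotonicity in $\de$, it follows that $\limsup_N\cE_N^\de(G)\le\mu\cE(G)$ for every $\de$. Approximating $u$ in the form norm by elements of $\cC$, and using the bound $\|f\|_2^2/\de$ for the error, we obtain
\begin{equation}\label{form2}
\limsup_N\cE_N^\de(u_N-G')\le\mu\cE(u-G'),\qquad G'\in\cC.
\end{equation}

On the other hand, the resolvent equation and \eqref{LZ} give, for large $N$,
\[
\cE_N^\de(u_N,G)=\frac1\de\int_0^\de E\big[(F-u_N)P_{tN^2}G\big]\,dt=E[(F-u_N)G]+O(\sqrt\de).
\]
Write $u_N=G'+(u_N-G')$, and use \eqref{form}, \eqref{form2} and Schwarz's inequality. Let $N\to\infty$, then $\de\downarrow0$, and finally $G'\to u$. We find
\begin{equation}\label{res}
E_\W[(F-u)G]=\mu\cE(u,G),\qquad G\in\cC.
\end{equation}

If $\mu=0$, then $u=F$. In that case \eqref{energy} and Proposition \ref{p:lower} give $\cE(F)=0$, which is false for $F(g)=\arctan\lan g,e_1\ran$. Hence $\mu>0$. Equation \eqref{res} now says that $u=\mathcal RF$, where $\mathcal R$ is the resolvent of $\mu\cE$ at $1$. In particular, the whole sequence converges.

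\emph{Step 2: equilibrium systems.} The linear span of the bounded increasing Lipschitz functions is an algebra that generates the Borel sets. It is therefore dense in $L^2(\W)$. Since resolvents are contractions,
\[
\|\mathcal R_NF-(\mathcal RF)(h^N)\|_2\to0
\]
for every bounded continuous $F$. The function $\mathcal RF$ is again bounded and continuous, so this extends to polynomials in the resolvent. By the Weierstrass and spectral theorems, it extends to the semigroups. The Markov property gives convergence of finite-dimensional distributions. With Lemma \ref{l:apriori}, the equilibrium process $h^N$ converges to the solution of \eqref{EW} with initial law $\W$ and fixed boundary values.

\emph{Step 3: the box.} Fix $\e>0$ such that the sphere of radius $\e$ about $\psi_0$ is $\W$-null. Draw a configuration from $\pi_N$ conditioned on $\|h^N-\psi_0\|_\infty<\e$, an event whose probability is bounded below. Shift it by $\pm\lceil3\e\sqrt N\rceil$ to obtain $\si^\pm_0$. Run $\si^\pm$ with the clocks of the process $\si$ in the box.

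Let $R=\Lambda_N\cap\{y>-N/2\}$. By Lemma \ref{l:sat}, w.o.p., each site of $R$ is at time $t_0$ either $+$-saturated for $\si^+$ or $-$-saturated for $\si$. The bottom boundary of $R$ is $+$-saturated for $\si^+$ throughout $[t_0,N^3]$. On the other three sides, $\si\le\si^+$ holds by the boundary conditions. Thus $\si_t\le\si_t^+$ in $R$. Symmetrically, $\si_t^-\le\si_t$ in $\Lambda_N\cap\{y<N/2\}$. The contour $\ga_t$ is connected and starts at height $0$, so Lemma \ref{l:order} gives, w.o.p.,
\begin{equation}\label{sandwich}
h_t^-(v_1)-r\le v_2\le h_t^+(v_1)+r\qquad(v\in V(\ga_t),\ t_0\le t\le N^3).
\end{equation}

By Step 2, each of the rescaled processes $h^\pm$ converges in law to $\psi$ when $N\to\infty$ and then $\e\downarrow0$. Choose $\e=\e_N\downarrow0$ so slowly that this convergence persists and \eqref{sandwich} holds with probability tending to $1$. Any joint limit of $(h^-,h^+)$ has ordered components with the same law, so the two components coincide. Both assertions now follow from \eqref{sandwich}.
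\end{proof}

\begin{proof}[Proof of Corollary \ref{c:eq}]
The rescaled equilibrium interface converges in law, in Hausdorff distance, to the graph of a Brownian bridge \cite{Hi}, \cite{DH}, \cite{GI}. The line considered in those papers differs from $\ga$ only by attached loops, which are of logarithmic size by the Peierls bound. Use Skorokhod's representation, condition on the interface, and apply the theorem on $[1,T+1]$. The limit is stationary, so the bridge is the invariant one, and we may shift time by $1$.
\end{proof}

\subsection{Interpretation of Theorem \ref{main}}

The constant $\kappa$ is the static stiffness, that is, the inverse of the variance parameter of the equilibrium bridge. By Lemma \ref{l:mu} below, $2\mu$ is the variance of the area swept by the interface per unit length and unit time. This is a Green--Kubo characterization of the mobility.

Starting from the flat ground state, $h^N(t,z)$ is asymptotically a centred Gaussian variable with variance
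\[
\sum_{j\ge1}\frac{e_j(z)^2}{\kappa\pi^2j^2}\big(1-e^{-2\mu\kappa\pi^2j^2t}\big).
\]
For $0<z<1$, this behaves like $\sqrt{2\mu t/(\pi\kappa)}$ as $t\downarrow0$. The width of the limit interface thus grows like $t^{1/4}$.

\section{Existence of the mobility}\label{s:mob}

\subsection{Locality of the motion}

Throughout this subsection,
\begin{equation}\label{range}
L^{3/2}\le T\le d^2,\qquad d<L/2.
\end{equation}
For an interval $I$ of $L$ columns, let $Y=\sum_{k\in I}(h_T(k)-h_0(k))$ be the area swept over $I$. Let $W$ be the $d$-neighbourhood of $I$.

\begin{prop}\label{p:loc}
Let $\si,\si'$ be equilibrium systems with sizes in $[L,L^{1.1}]$, whose strips contain the $2d$-neighbourhood of $I$. Suppose that they use the same clocks over $W$, and that $h_0=h_0'$ on $W$ w.o.p. Then
\[
\|Y-Y'\|_2\le C(T/d^2)^{1/12}\sqrt{TL}.
\]
\end{prop}

\begin{proof}
Put $\eta=\sqrt T/d\in[L^{-1/4},1]$. We construct a process that lies above both systems, although its swept area has small mean.

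\emph{Step 1: the barrier.} Fix a smooth $\chi\ge0$ supported in $(\frac14,\frac34)$, with integral $1$. Set
\[
\theta(k)=\pm d^{-1/2}\chi\big(\operatorname{dist}(k,I)/d\big),
\]
with the plus sign to the right of $I$ and the minus sign to the left. For the inner pieces of $\si_0$, put $\vartheta_i=\theta(k_i)\xi_i1_{\{|\xi_i|\le\ell\}}$. Independently for each $i$ with $\vartheta_i<0$, reflect $\om_i$ vertically with probability $\tanh|\vartheta_i|$. The new decorated interface has density
\[
\rho=\prod_i\frac{e^{\vartheta_i}}{\cosh\vartheta_i}
\]
with respect to the old law. Add the gas avoiding it, and place the result so that $h_0''=h_0+3r$ at the left end of $I$. Run it with the clocks of $\si$, and call the process $\si''$.

Averaging over the signs gives $E\rho^4\le E\exp(8\sum_i\vartheta_i^2)$. For independent pieces, the conditional mean of $e^{8\vartheta_i^2}$ given the preceding pieces is at most $1+16\bar s\,\theta(k_i)^2$. Since $\sum_k\theta(k)^2\le C$, Corollary \ref{c:stat}(a) yields
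\begin{equation}\label{rho4}
\|\rho\|_4\le C.
\end{equation}
Hence the moment bounds and overwhelming events of Sections \ref{s:set} and \ref{s:proj} remain valid for $\si''$.

Let $g$ be $\theta^2$, or $|\theta|$ restricted to one side of $I$. For independent pieces, $\sum_ig(k_i)(\xi_i^2-a_i/\kappa)$ is a martingale with $O(d)$ nonzero increments. By Burkholder's inequality, the smoothness of $\chi$ and Corollary \ref{c:stat}, we have w.o.p.
\begin{equation}\label{LLN}
\sum_ig(k_i)\xi_i^2=\kappa^{-1}\sum_kg(k)+O\big(L^{1/100}\sqrt d\,\|g\|_\infty\big).
\end{equation}

Each reflection raises the part of the interface beyond it, as seen from $I$. Given the pieces up to reflection, the total rise on either side is a sum of independent variables in $[0,2\ell]$. Its mean is $\sum|\xi_i|\tanh|\vartheta_i|$, which is $(1+o(1))\sqrt d/\kappa$ by \eqref{LLN}. Let $k_\pm$ be the two columns at distance $\lfloor0.9d\rfloor$ from $I$. Chernoff's bound shows that, w.o.p.,
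\begin{equation}\label{gap}
h_0''-h_0=3r\ \text{ on }I,\qquad h_0''-h_0\ge2r\ \text{ on }W,\qquad(h_0''-h_0)(k_\pm)\ge\frac{\sqrt d}{2\kappa}.
\end{equation}

\emph{Step 2: the mean of $Y''$.} Let $U=\sum_k\theta(k)(h(k+1)-h(k))$. The increments of $\theta$ are $O(d^{-3/2})$, so w.o.p.\ $\sum_i\vartheta_i=U+O(\ell^2d^{-1/2})$. Expanding $\log\cosh$ and using \eqref{LLN}, we get w.o.p.
\[
\log\rho=U-c+O(L^{1/100}d^{-1/2})=U-c+O(\eta),
\]
where $c$ is deterministic. The last equality uses \eqref{range}.

For $M\ge1$, put $f=e^{U-c}\wedge M$. Then $\|\rho-f\|_2\le C(M^{-1}+M\eta)$ by \eqref{rho4}. Reversibility gives
\[
E[f(\si_0)Y]=-\tfrac12E\big[(f(\si_T)-f(\si_0))Y\big].
\]
The function $f$ is $M$-Lipschitz in $U$. Summation by parts and \eqref{LZ} give $\|U_T-U_0\|_2\le C\sqrt T/d=C\eta$. Taking $M=\eta^{-1/2}$, we obtain
\begin{equation}\label{mean}
|EY''|=|E[\rho Y]|\le C\eta^{1/2}\sqrt{TL}.
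\end{equation}

\emph{Step 3: comparison.} Let $A$ be the event that none of $h,h',h''$ moves by more than $\sqrt d/(8\kappa)$ at $k_\pm$ during $[0,T]$. By \eqref{quarter} with large $p$, we have $P(A^c)\le C\eta^2$.

Let $R$ be the rectangle strictly between the columns $k_\pm$, with rows within distance $L$ of the initial height at the left end of $I$. By \eqref{reg}, w.o.p.\ all three interfaces stay within $O(L^{0.6})$ of that height. By \eqref{gap} and Lemma \ref{l:sat}, the spins of $\si$ and $\si'$ are below those of $\si''$ on $R$ at time $t_0$. On $A$, the same holds on $\partial R$ during $[t_0,T]$. Monotonicity and Lemma \ref{l:order} therefore give
\[
\max(Y,Y')\le Y''+4rL
\]
on $A$, apart from an event of negligible probability.

Now $EY=0$, and $rL\le C\eta^{1/2}\sqrt{TL}$. Using \eqref{mean}, and Schwarz's inequality on the exceptional event, we get
\[
E|Y''+4rL-Y|=EY''+4rL+2E(Y-Y''-4rL)_+\le C\eta^{1/2}\sqrt{TL}.
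\]
The same bound holds for $Y'$. Hence $\|Y-Y'\|_1\le C\eta^{1/2}\sqrt{TL}$. Interpolation with the $L^4$ bound in \eqref{LZ} proves the proposition.
\end{proof}

The \emph{reference system} is the equilibrium system of size $3L$, with $I$ its middle third. For this system, define
\[
m(L,T)=\frac{E[Y^2]}{2TL}.
\]
This is bounded for $T\ge1$ by \eqref{LZ}, and non-increasing in $T$ by the spectral theorem.

\begin{cor}\label{c:dec}
Consider an equilibrium system of size at most $L^{1.1}$. Let $I_1,\dots,I_n$ be intervals of $L$ columns, at distance at least $4d$ from each other and from the sides, with swept areas $Y_j$. On an extended space there are copies $Z_j$ of the swept area of the reference system such that
\[
\|Y_j-Z_j\|_2\le C(T/d^2)^{1/12}\sqrt{TL}.
\]
Given the $\si$-field $\cF_0$ of all initial data, the $Z_j$ are independent, and their conditional laws form an i.i.d.\ sequence.
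\end{cor}

\begin{proof}
By Corollary \ref{c:stat}(d), there are independent reference configurations that, after translation, have w.o.p.\ the same pieces as the given system over the disjoint windows $W_j$. Drive the $j$th one by the given clocks over $W_j$, and by its own independent clocks elsewhere. Its conditional law does not depend on the translation. Now apply Proposition \ref{p:loc}.
\end{proof}

\subsection{Passage to large scales}

\begin{lem}\label{l:mu}
There is $\mu\in[0,\infty)$ such that
\[
\lim_{\de\downarrow0}\limsup_{L\to\infty}|m(L,\de L^2)-\mu|=0.
\]
\end{lem}

\begin{proof}
Let $T=\de L^2$, where $\de$ is small and $\de\ge L^{-1/2}$. Let $\de^{-1/100}\le L'/L\le\de^{-1/40}$. We claim that
\begin{equation}\label{step}
\big|m(L',T)^{1/2}-m(L,T)^{1/2}\big|\le C\de^{1/200}.
\end{equation}
Put $d=\lceil\de^{1/4}L\rceil$. In the middle third of the system of size $3L'$, place $n=\lfloor L'/(L+4d)\rfloor$ intervals as in Corollary \ref{c:dec}. They leave a fraction $O(\de^{1/100})$ of it uncovered. By \eqref{LZ}, the uncovered columns contribute $O(\de^{1/200}\sqrt{TL'})$ to the swept area in $L^2$. Replacing all $Y_j$ by $Z_j$ costs
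\[
Cn\de^{1/24}\sqrt{TL}\le C\de^{1/24-1/80}\sqrt{TL'}.
\]
The $Z_j$ are independent and centred, so $\|\sum_jZ_j\|_2^2=2TnL\,m(L,T)$. This proves \eqref{step}.

Fix a small $\de_0$ and $L_0\ge\de_0^{-2}$. Define
\[
\de_j=2^{-j}\de_0,\qquad L_{j+1}=\lceil\de_j^{-1/100}L_j\rceil,\qquad T_j=\de_jL_j^2.
\]
We may assume $L_{j+1}\ge4L_j$. Then $T_{j+1}\ge T_j$ and $\de_j\ge L_j^{-1/2}$. By \eqref{step} and monotonicity in time,
\[
m(L_j,T_j)^{1/2}\le m(L_0,T_0)^{1/2}+C\de_0^{1/200}\quad\text{for all }j.
\]
Given $\de>0$ and a large $L$, choose $j$ with $L_{j+1}\le L<L_{j+2}$. Then \eqref{step} applies to the pair $(L_j,L)$, and $T_j\le\de L^2$. Hence
\[
\limsup_Lm(L,\de L^2)^{1/2}\le\liminf_{L_0}m(L_0,\de_0L_0^2)^{1/2}+C\de_0^{1/200}.
\]
The lemma follows with $\mu=\sup_\de\limsup_Lm(L,\de L^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:short}]
Fix $n$, and put $L=\lfloor N/(n+1)\rfloor$, $d=\lfloor L/(10n)\rfloor$ and $T=\de N^2$. For small $\de$ and large $N$, Corollary \ref{c:dec} applies to $n$ intervals $I_j$. Let $c_j=\fa(\min I_j/N)$. By \eqref{LZ} and that corollary,
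\[
\Big\|N^{3/2}\lan h^N(\de)-h^N(0),\fa\ran-\sum_jc_jZ_j\Big\|_2\le\big(\e_n+C_n\de^{1/12}\big)\sqrt{TN},
\]
where $\e_n\to0$ as $n\to\infty$.

Let $b_j$ and $w_j$ be the mean and variance of $Z_j$ given $\cF_0$. Then
\[
E\Big[\Big(\sum_jc_jZ_j\Big)^2\,\Big|\,\cF_0\Big]=\Big(\sum_jc_jb_j\Big)^2+\sum_jc_j^2w_j.
\]
The pairs $(b_j,w_j)$ are i.i.d., and $Eb_j=0$. The identity $(1-P_T)^2=2(1-P_T)-(1-P_{2T})$ gives
\[
Eb_j^2=2TL\big(m(L,T)-m(L,2T)\big),\qquad Ew_j=2TL\,m(L,2T).
\]
Also, $Ew_j^2\le C(TL)^2$ by \eqref{LZ}.

Divide by $2TN$, and let $N\to\infty$, $\de\downarrow0$ and $n\to\infty$, in this order. By Lemma \ref{l:mu}, the first term tends to $0$ in $L^1$. The second has mean tending to $\mu\|\fa\|^2$ and standard deviation $O(n^{-1/2})$.
\end{proof}

\section{Lower bound for the Dirichlet form}\label{s:pos}

\subsection{Exchange of two pieces}

Let $\tau_i$ exchange the pieces $\om_i$ and $\om_{i+1}$ if both are inner, and let it be the identity otherwise. By Proposition \ref{p:ren}, $\tau_i$ preserves the law of $\om$. Such exchanges are familiar from the theory of non-gradient systems \cite{Va}. Here we must realize them by single spin flips in the presence of the bulk.

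Given $\om$, apply Lemma \ref{l:couple} to the interfaces of $\om$ and $\tau_i\om$. This produces a configuration $\si^i$ such that $(\tau_i\om,\si^i)$ has the law of $(\om,\si)$. With $K$ as in that lemma, set
\[
J_i=|\om_i|+|\om_{i+1}|+|K|.
\]
When one of the two pieces is not inner, we omit the index $i$ from all sums.

\begin{lem}\label{l:swap}
We have
\begin{equation}\label{J}
E\big[e^{3\beta J_i/2}\,\big|\,\om\big]\le Ce^{(3\beta/2+3)(|\om_i|+|\om_{i+1}|)}.
\end{equation}
For every $F$ with $|F|\le1$, up to a negligible error that does not depend on $F$,
\begin{equation}\label{swap}
\sum_iE\big[e^{-3\beta J_i/2}\big(F(\si)-F(\si^i)\big)^2\big]\le C\cE_N(F).
\end{equation}
\end{lem}

\begin{proof}
The two vertex sets differ in at most $4+3(|\om_i|+|\om_{i+1}|)$ vertices. For large $\beta$, the sum of $(3e^{-\beta/2})^{|K_0|}$ over the nonempty connected edge sets $K_0$ through a given vertex is at most $1$. Lemma \ref{l:couple} then gives \eqref{J}.

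Consider the smallest rectangle containing $K$ and the portions of the interface in the two pieces, both before and after the exchange. Let $B_i$ be the set of its sites, with $w_1$ columns and $w_2$ rows. The configurations $\si$ and $\si^i$ agree outside $B_i$.

The two pieces span at most $2+\frac12(|\om_i|_1+|\om_{i+1}|_1)$ columns. In both orders together, their vertical range is at most $|\om_i|_2+|\om_{i+1}|_2$. A component of $K$ crosses every row and column in its range at least twice. Consequently,
\begin{equation}\label{geom}
3\min(w_1,w_2)\le2w_1+w_2\le J_i+6.
\end{equation}

For a rectangle $B$ with any boundary condition, the canonical path bound \cite{Ma} reads
\begin{equation}\label{canon}
\Var_BF\le C|B|\,e^{4\beta\min(w_1,w_2)}\sum_{x\in B}E_B[\Var_xF].
\end{equation}
Here $E_B$ and $\Var_B$ are conditional on the spins outside $B$. To recall the proof, join two configurations by flipping sites in lexicographic order, sweeping along the longer side. A pair whose path uses a given flip is encoded by the complementary configuration. This costs at most $e^{4\beta}$ for each of the at most $\min(w_1,w_2)+1$ bonds between swept and unswept sites.

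On $\{B_i=B\}$, we have $E_BF(\si)=E_BF(\si^i)$, and $k_i$ is one of the $w_1$ columns of $B$. The column $k_i$ is unchanged by $\tau_i$, and distinct indices have distinct columns. Since $(\om,\si)$ and $(\tau_i\om,\si^i)$ have the same law,
\[
\sum_iE\big[1_{\{B_i=B\}}(F(\si)-F(\si^i))^2\big]\le4w_1E[\Var_BF].
\]
W.o.p., every $B_i$ consists of active sites. By \eqref{geom} and \eqref{canon}, the left side of \eqref{swap} is therefore bounded, up to a negligible error, by
\[
C\sum_Bw_1^2w_2\,e^{(4/3-3/2)\beta(2w_1+w_2)}\sum_{x\in B}E[\Var_xF],
\]
where $B$ runs over the active rectangles. Each site lies in at most $w_1w_2$ rectangles of a given shape. The sum is thus at most $C\cE_N(F)$.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Let $G\in\cC$ and $\fa\in C_c^\infty(0,1)$. Put $z_i=i\bar a/N$ and $\Delta_i=\xi_i-\xi_{i+1}$. A superscript $i$ denotes evaluation at $\si^i$. Since $\Delta_i$ changes sign under $\tau_i$,
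\[
E[u_NG\Delta_i]=\tfrac12E\big[(u_N-u_N^i)G\Delta_i\big]+\tfrac12E\big[u_N(G-G^i)\Delta_i\big].
\]
In the last term we have replaced $u_N^i$ by $u_N$. This is allowed because $(G-G^i)\Delta_i$ is a $\tau_i$-invariant function of $\om$.

Multiply by $\sqrt N\fa(z_i)$ and sum over $i$. By Corollary \ref{c:stat}(a), the law of large numbers holds in $L^1$ for integrable functions of $(\om_i,\om_{i+1})$, and $\max_i|k_i/N-z_i|\to0$ in probability. Two summations by parts give
\[
\sqrt N\sum_i\fa(z_i)\Delta_i+\bar a\lan h^N,\fa''\ran\longrightarrow0\quad\text{in }L^1.
\]
The exchange changes the area under the interface by
\[
\sum_k\big(h(k)-h^i(k)\big)=a_{i+1}\xi_i-a_i\xi_{i+1}=:\alpha_i.
\]
By independence and reflection symmetry, $E_{p\otimes p}[\alpha_i\Delta_i]=2\bar a\bar s$. Taylor's formula gives $G-G^i=N^{-3/2}\alpha_iDG(k_i/N)$ w.o.p., up to an error $O(N^{-5/2}\ell^4)$. Hence
\[
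\frac{\sqrt N}2\sum_i\fa(z_i)(G-G^i)\Delta_i-\bar s\lan DG,\fa\ran\longrightarrow0\quad\text{in }L^1.
\]

Now take a finite sum $\Phi(g,z)=\sum_jG_j(g)\fa_j(z)$ of such products, and define its divergence
\[
D^*\Phi(g)=-\sum_j\big(\kappa G_j(g)\lan g,\fa_j''\ran+\lan DG_j(g),\fa_j\ran\big).
\]
Since $\bar a=\kappa\bar s$, the preceding limits show that
\[
\bar s\,E_\W[u\,D^*\Phi]=\lim_N\frac{\sqrt N}2\sum_iE\big[(u_N-u_N^i)\Phi(h^N,z_i)\Delta_i\big].
\]
Apply Schwarz's inequality with the weights $e^{\mp3\beta J_i/2}$. The first factor is controlled by \eqref{swap}. For large $\beta$, the right side of \eqref{J}, multiplied by $\Delta_i^2$, is $p\otimes p$-integrable. The law of large numbers therefore gives
\[
\limsup_N\frac1N\sum_iE\big[\Phi(h^N,z_i)^2\Delta_i^2e^{3\beta J_i/2}\big]\le CE_\W\|\Phi\|^2.
\]
We conclude that
\[
|E_\W[u\,D^*\Phi]|^2\le C\liminf_NN^2\cE_N(u_N)\cdot E_\W\|\Phi\|^2.
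\]

By Riesz's theorem, there is $\Theta\in L^2(\W\otimes dz)$ with $E_\W[u\,D^*\Phi]=E_\W\lan\Theta,\Phi\ran$, and its squared norm is at most $C\liminf N^2\cE_N(u_N)$. The variable $-\lan g,\fa''\ran=\int\fa'\,dg$ depends continuously on $\fa\in H_0^1(0,1)$, so we may pass to $\fa=e_j$. The identity then says that $\lan\Theta,e_j\ran$ is the weak derivative of $u$ in the Gaussian coordinate $\hat g_j$. Expanding $u$ in Hermite polynomials shows that it lies in the domain of $\cE$, with $\cE(u)=E_\W\|\Theta\|^2$.
\end{proof}

\appendix

\section{Renewal structure of the interface}\label{a:ren}

The construction below is the low temperature form of Ornstein--Zernike theory; see \cite{DKS} and \cite{CIV}. We include it because the exponent $2\beta-c_0$ matters in Section \ref{s:pos}. In this appendix, $c$ denotes absolute constants.

\begin{proof}[Proof of Proposition \ref{p:ren}]
By the cluster expansion \cite{KP}, the probability in \eqref{weight} equals
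\[
\exp\Big(-\sum_{A:\,V(A)\cap V(\ga)\ne\emptyset}\phi(A)1_{\{A\subset\text{strip}\}}\Big).
\]
Here $A$ runs over the finite connected unions of closed contours. The function $\phi$ is invariant under lattice symmetries and satisfies $|\phi(A)|\le\bar\phi(A):=e^{-(2\beta-c)|A|}$.

Let $\alpha=\sum_{A\ni v}\bar\phi(A)<\frac12$, where the sum is taken in the whole plane. As in \cite{DKS}, define for $A$ meeting $\ga$
\[
\Psi(A,\ga)=\bar\phi(A)\,|V(A)\cap V(\ga)|-\phi(A)1_{\{A\subset\text{strip}\}}\ \ge0.
\]
The weight \eqref{weight} becomes
\[
e^{-2\beta|\ga|-\alpha|V(\ga)|}\sum_{\mathcal A}\prod_{A\in\mathcal A}\big(e^{\Psi(A,\ga)}-1\big),
\]
where $\mathcal A$ runs over the finite families of distinct sets meeting $\ga$. These sets are the decorations, and the summands define the law of $(\ga,\mathcal A)$.

Cut at every column that is crossed by exactly one edge of $\ga$ and by no decoration. The weight factorizes over the resulting pieces, and only the first and last factors feel the boundary.

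For an inner piece, let $|\om|_1$ be the number of horizontal edges of $\ga$ and of the decorations, minus $a$. The two half-edges at the ends count as one edge. Let $|\om|_2$ be the corresponding number of vertical edges. Define these quantities for the end pieces in the same way, by subtracting the minimal possible length. Each uncut column is crossed by at least three edges of $\ga$, or by at least two edges of a decoration. Hence $|\om|_1\ge2(a-1)$.

Multiply the weight of each piece by $e^{(2\beta+\lambda)a}$, where $|\lambda|\le1$. This does not change the law, because the spans sum to $N$. The unique inner piece of excess $0$ then has weight $e^{\lambda-\alpha}$. There are at most $e^{cm}$ pieces of excess $m\ge1$, each of weight at most $e^{-(2\beta-c)m}$. For large $\beta$, the total weight of the inner pieces is therefore less than $1$ at $\lambda=-1$, and greater than $1$ at $\lambda=\alpha$. Choose $\lambda$ so that it equals $1$. This defines $p$, and normalizing the weights of the end pieces defines $q$ and $q_*$.

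The exponential moments and the symmetry follow from the construction. Finally, a decorated interface with no cut has excess at least $2(N-1)$. The same counting shows that such interfaces have exponentially small weight.
\end{proof}

\begin{proof}[Proof of \eqref{sens}]
Let $A_x$ be the event that flipping the spin at $x$ changes $\ga$. It is invariant under that flip. On $A_x$, the interface passes through a corner of the unit square centred at $x$. Let $D_x$ be $4$ plus the total length of the closed contours through these corners, before and after the flip.

The old and new interfaces differ only along these contours and the square. Hence $\sum_k|\nabla_xh(k)|\le D_x^2$, and $\nabla_xh(k)=0$ for $|k-x_1|>D_x$. Schwarz's inequality gives
\[
\sum_x\big(\nabla_xH(\fa)\big)^2\le4\sum_{k,j}\frac{\fa(k)^2}{(1+|k-j|)^2}\,X_j,\qquad X_j=\sum_{x:\,x_1=j}1_{A_x}D_x^6.
\]
It remains to bound the moments of $X_j$.

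Let $n_j$ be the number of squares in column $j$ that touch $\ga$. Its moments are bounded by Corollary \ref{c:stat}(b). A flip changes probabilities by a factor at most $e^{8\beta}$. The Peierls bound given $\ga$ therefore yields $\sum_{x:\,x_1=j}E[1_{A_x}D_x^q]\le C_qE[n_j]$ for every $q$. By the H\"older and Schwarz inequalities,
\[
EX_j^p\le\big(En_j^{2p-1}\big)^{1/2}\Big(\sum_{x:\,x_1=j}E[1_{A_x}D_x^{12p}]\Big)^{1/2}\le C_p.\qedhere
\]
\end{proof}

\section{A result of Lubetzky, Martinelli, Sly and Toninelli and its application}\label{a:LMST}

\begin{thm}[{\cite[Corollary 2]{LMST}}]\label{t:LMST}
For every $\beta>\beta_c$ there is $c(\beta)$ such that the heat-bath dynamics on a square of side $\ell$, with all-plus boundary condition, has mixing time at most $\ell^{c(\beta)\log\ell}$.
\end{thm}

For $\ell=\lceil\log^2L\rceil$, this bound is $L^{o(1)}$. The distance to equilibrium after time $t_0$ is therefore negligible.

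\begin{proof}[Proof of Lemma \ref{l:sat}]
By symmetry, it suffices to treat $+$-saturation. Fix a site $x$ and a time $s\in\{0,t_0,2t_0,\dots\}$; in case (b), $s=0$. Condition on an interface $\ga_s$ for which $x$ satisfies the hypothesis. In case (a), we may assume that $\ga_s$ satisfies \eqref{reg}. By \eqref{reg} or \eqref{prep}, the square of radius $r/2$ around $x$ lies below $\ga_s$.

Let $\pi^+$ be the Gibbs measure on the same domain with all-plus boundary condition. Let $B$ be the square of radius $t_0^2$ around $x$. A component of $K$ in Lemma \ref{l:couple} that meets $\ga_s$, and also meets or surrounds $B$, has at least $r/4$ edges. Thus $\si_s$ can be coupled to equal a sample of $\pi^+$ on $B$, w.o.p. If instead $\si_0=\si^{\ga_0}$, it dominates such a sample on $B$.

Let $x'$ be $x$ or one of its neighbours in the domain, and let $s+t_0\le t\le s+2t_0$. W.o.p., no chain of successive rings at neighbouring sites leads from outside $B$ to $x'$ within time $2t_0$. Monotonicity and the stationarity of $\pi^+$ give, up to a negligible error,
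\[
E[\si_t(x')]\ge\pi^+(\si(x')).
\]

On the other hand, Theorem \ref{t:LMST} shows that $E[\zeta_t^+(x')]$ differs negligibly from the equilibrium mean in $Q_x$ with plus boundary condition. By Lemma \ref{l:couple}, that mean differs from $\pi^+(\si(x'))$ by $O(e^{-c\ell})$ for some $c>0$. Since $\si_t\le\zeta_t^+$ in $Q_x$, the probability that $\si_t(x')\ne\zeta_t^+(x')$ is negligible.

After time $s+t_0$, a discrepancy at $x$ can be created only if its clock rings while there is a discrepancy at a neighbour. The expected number of such rings before time $s+2t_0$ is negligible. A union bound over the polynomially many pairs $(x,s)$ completes the proof.
\end{proof}

\end{document}
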